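# Derived prismatic Dieudonné theory and a global Raynaud theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend prismatic Dieudonné theory to an equivalence of derived categories. Over a $p$-complete ring $R$ with bounded $p^\infty$-torsion, the bounded derived category of finite locally free commutative $p$-group schemes is equivalent to the category of all $p$-power torsion perfect $F$-gauges with Hodge–Tate weights in $\{0,1\}$. The analogous statement for $p$-divisible groups holds when $\Omega^1_{R/p}$ is finitely generated, and can fail otherwise. As a consequence, every finite locally free commutative $p$-group scheme over a $p$-complete ring is the kernel of an isogeny of $p$-divisible groups over that same ring.

## 1. Introduction

Fix a prime $p$; the case $p=2$ is allowed. Unless stated otherwise, $R$ is a $p$-complete ring with bounded $p^\infty$-torsion. We consider three exact categories, with exactness in the sense of fppf sheaves:

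- $\mathrm{BT}(R)$, the $p$-divisible groups;
- $\mathrm{BT}_n(R)$, the $n$-truncated Barsotti–Tate groups;
- $\mathrm{FFG}(R)$, the finite locally free commutative group schemes of $p$-power order.

Let $R^{\rm syn}$ be the syntomification of Drinfeld and Bhatt–Lurie, and put $R^{\rm syn}_n=R^{\rm syn}\otimes^{\mathbb L}\mathbb Z/p^n$. Let $\mathcal P(R)$ and $\mathcal P_n(R)$ be the stable $\infty$-categories of perfect complexes on these stacks with Hodge–Tate weights in $\{0,1\}$. Write $\mathcal V(R)$ and $\mathcal V_n(R)$ for their subcategories of vector bundles. Let $\mathcal P_{\rm tors}(R)\subset\mathcal P(R)$ consist of the objects killed by a power of $p$, and let $\mathcal F(R)\subset \mathcal P_{\rm tors}(R)$ consist of those of Tor amplitude in $[-1,0]$.

### Previous results

Anschütz and Le Bras [AL] classified $p$-divisible groups over quasisyntomic rings by admissible prismatic Dieudonné crystals. Guo–Li [GL] and Mondal [Mo] expressed this in terms of $F$-gauges, and Mondal also treated finite group schemes. Gardner–Madapusi [GM] removed the quasisyntomic hypothesis, proving
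$$\mathrm{BT}(R)\simeq\mathcal V(R),\qquad \mathrm{BT}_n(R)\simeq\mathcal V_n(R).\tag{1}$$
Madapusi–Mondal [MM] then proved an exact equivalence
$$\mathrm{FFG}(R)\simeq\mathcal F(R).\tag{2}$$
Hoff–Lau [HL] gave another classification of $p$-divisible groups over general bases, by sheared displays.

These results identify $\operatorname{Hom}$ and $\operatorname{Ext}^1$. They do not address higher extensions or $F$-gauges of arbitrary amplitude. The known resolution theorems over general bases are local. By Raynaud's theorem [BBM, 3.1.1], an object of $\mathrm{FFG}(R)$ embeds in a $p$-divisible group Zariski locally. Madapusi–Mondal prove a pro-étale local analogue for $\mathcal F(R)$ on the way to (2).

### New results

We use cohomological degrees. A perfect complex is *connective* if it has Tor amplitude in $(-\infty,0]$. A map of connective perfect complexes is a *surjection* if its fibre is connective.

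**Theorem A.** *Let $M\in\mathcal P(R)$ be connective. Suppose that $M$ is killed by a power of $p$, or that $\Omega^1_{(R/p)/\mathbb F_p}$ is finitely generated. Then there is a surjection $V\to M$ with $V\in\mathcal V(R)$.*

**Theorem B.** *The equivalences (1) and (2) extend to bounded derived categories as follows.*

1. *For every $R$ and every $n\ge1$,*
$$D^b(\mathrm{FFG}(R))\simeq\mathcal P_{\rm tors}(R),\qquad D^b(\mathrm{BT}_n(R))\simeq\mathcal P_n(R).$$
2. *If $\Omega^1_{(R/p)/\mathbb F_p}$ is finitely generated, then*
$$D^b(\mathrm{BT}(R))\simeq\mathcal P(R).$$
3. *For every $R$, the functor $D^b(\mathrm{BT}(R))\to\mathcal P(R)$ acts on mapping spectra as $p$-completion.*
4. *If $K$ is a purely transcendental extension of $\mathbb F_p$ of countably infinite transcendence degree, then $D^b(\mathrm{BT}(K))\to\mathcal P(K)$ is neither full nor essentially surjective.*

The hypothesis of part 2 holds whenever $R/p$ is $F$-finite. This includes semiperfectoid rings and algebras topologically of finite type over $\mathbb Z_p$ or over a perfectoid ring, with no restriction on singularities.

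**Corollary C (global Raynaud theorem).** *Over any $p$-adically complete ring, every finite locally free commutative group scheme of $p$-power order is the kernel of an isogeny of $p$-divisible groups.*

**Corollary D.** *The Yoneda groups $\operatorname{Ext}^i$ vanish in $\mathrm{FFG}(R)$ for $i\geq4$, and this bound is optimal. They vanish for $i\ge3$ in $\mathrm{BT}_n(R)$, and also in $\mathrm{BT}(R)$ if $\Omega^1_{(R/p)/\mathbb F_p}$ is finitely generated.*

The equivalences (1) and (2) are inputs to our proof; we do not reprove them.

### Method

The global obstructions lie in degree two syntomic cohomology. In §3 we kill them by forming extensions with copies of a constant supersingular $F$-gauge. This produces resolutions after an étale cover and also after a Frobenius pullback. In §5 we remove the Frobenius pullback using group schemes of height one.

The cohomological description in §3 is a form of the Artin–Milne sequence [AM]; compare [Dr], [GM] and [MO]. The construction of the extensions is motivated by the description of $p$-torsion Brauer classes by differential forms [KOS].

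## 2. Preliminaries

### 2.1. Results used

We follow the conventions of [GM]. A perfect complex $N$ on $R^{\rm syn}$ has Hodge graded pieces $\mathrm{gr}^iN$, which are perfect over $R$. On $R_n^{\rm syn}$ they are perfect over $R\otimes^{\mathbb L}\mathbb Z/p^n$. We have $\mathrm{gr}^i(N\{1\})\simeq\mathrm{gr}^{i+1}N$. Weights in $\{0,1\}$ means that $\mathrm{gr}^iN=0$ for $i\neq-1,0$. Weights $\le1$ means that $\mathrm{gr}^iN=0$ for $i<-1$.

**(I) Foundations** ([Bh], [GM, §6]). The stack $R^{\rm syn}$ is obtained from the filtered prismatization $R^{\mathcal N}$ by gluing two disjoint open copies of the prismatization. Perfect complexes satisfy quasisyntomic descent, in particular étale descent, and $\mathcal P(R)=\lim_n\mathcal P_n(R)$. For semiperfectoid $R$, the stack $R^{\mathcal N}$ is the formal Rees stack of the Nygaard filtration.

The weights and Tor amplitude of $N$ can be checked on $\mathrm{gr}^\bullet N$ at the points of $\operatorname{Spec}R/p$. For the amplitude, apply graded Nakayama to $N$ and $N^\vee$ on a semiperfectoid cover. In particular, surjectivity is an open condition and is insensitive to nilpotent thickenings.

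**(II) Representability** ([GM, Theorems F and H], [MM, Theorem 4.2.1]). The functor $C\mapsto\mathcal P_n(C)^\simeq$ on animated rings is a derived $p$-adic formal Artin stack, locally of finite presentation. If $C$ is a $p$-complete animated ring and $N$ is perfect on $C_n^{\rm syn}$ with weights $\le1$, then
$$\Gamma_{\rm syn}(N):C'\longmapsto\tau^{\le0}R\Gamma((C')_n^{\rm syn},N)$$
is such a stack over $C$. Its tangent complex is the pullback of $\mathrm{gr}^{-1}N[-1]$, viewed as a complex over $C$.

**(III) Classification** ([GM, Theorem A], [MM, Theorems A and B]). The equivalences (1) and (2) are covariant and compatible with base change. In particular, $\mathcal V(R)$, $\mathcal V_n(R)$ and $\mathcal F(R)$ are ordinary categories. Write $\mathbb M$ for the functors from groups to gauges, and $\mathcal G$ for the inverse of (2).

Let $i:R_n^{\rm syn}\to R^{\rm syn}$ be the inclusion. The group attached to $V\in\mathcal V_n(R)$ is $\mathcal G(i_*V)$. The $p$-divisible group attached to $V\in\mathcal V(R)$ has $p^n$-torsion $\mathcal G(V/p^n)$. The gauges $\mathcal O$ and $\mathcal O\{1\}$ correspond to $\mathbb Q_p/\mathbb Z_p$ and $\mu_{p^\infty}$. For $N\in\mathcal F(R)$ there is a natural isomorphism
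$$R\Gamma(R^{\rm syn},N)\simeq R\Gamma_{\rm fppf}(\operatorname{Spf}R,\mathcal G(N)).$$

The exact sequences of gauges are the cofibre sequences, so the admissible epimorphisms are the surjections. Both $i_*$ and reduction modulo $p^n$ preserve and detect surjections. Hence the exactness of (2) shows that (1) also identifies the exact structures.

**Lemma 2.1.** *Let $g:V\to V'$ in $\mathcal V(R)$ correspond to $G\to G'$. Then $G\to G'$ is an isogeny if and only if $\operatorname{cofib}(g)$ is killed by a power of $p$. In this case its kernel is $\mathcal G(\operatorname{cofib}g)$, naturally in $g$ and $R$.*

*Proof.* Both conditions are equivalent to the existence of $g'$ with $gg'=p^k$ and $g'g=p^k$ for some $k$. Given $g'$, there are exact sequences in $\mathcal F(R)$
$$\operatorname{cofib}g\to V/p^k\to\operatorname{cofib}g',\qquad \operatorname{cofib}g'\to V'/p^k\to\operatorname{cofib}g.$$
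The composite $V/p^k\to\operatorname{cofib}g'\to V'/p^k$ is induced by $g$. Applying $\mathcal G$ identifies $\mathcal G(\operatorname{cofib}g)$ with $\ker(G[p^k]\to G'[p^k])=\ker(G\to G')$. Since $g'$ is determined by $g$ and $k$, this identification is natural and independent of $k$. ∎

### 2.2. Derived categories

The bounded derived $\infty$-category $D^b(\mathcal E)$ of an exact category is the universal stable $\infty$-category receiving an exact functor from $\mathcal E$ ([BCKW, §7.4], [Kl]).

Let $\mathcal E$ be a full additive subcategory of a stable $\infty$-category $\mathcal C$, closed under extensions and without negative Ext groups. We obtain a functor $\rho:D^b(\mathcal E)\to\mathcal C$, bijective on $\operatorname{Ext}^i$ between objects of $\mathcal E$ for $i\le1$. This defines the functors in Theorem B.

For $V\in\mathcal E$, call a class in $\operatorname{Ext}^i(V,W)$ *effaceable* if it is killed by some admissible epimorphism $V'\to V$. The next two lemmas are standard.

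**Lemma 2.2.** *Let $W$ be a bounded complex in $\mathcal E$ in degrees $\le0$. Suppose that, for all $V\in\mathcal E$, the map*
$$\operatorname{Ext}^i_{D^b(\mathcal E)}(V,W)\to\operatorname{Ext}^i_{\mathcal C}(V,\rho W)$$
*is bijective for $i\le0$, and that all classes in its target are effaceable for $i\ge1$. Then it is bijective for all $i$.*

*Proof.* For $i\ge1$, classes in the source are effaceable, by Yoneda's description of Ext and dévissage on $W$. So on either side a class of degree $i$ is the boundary of a class in $\operatorname{Ext}^{i-1}(V'',W)$, for some exact sequence $V''\to V'\to V$. That boundary vanishes exactly when the class comes from $\operatorname{Ext}^{i-1}(V',W)$. Surjectivity and injectivity follow by induction on $i$. ∎

**Lemma 2.3.** *Let $(\mathcal C,\mathcal E)$ be one of $(\mathcal P(R),\mathcal V(R))$, $(\mathcal P_n(R),\mathcal V_n(R))$ and $(\mathcal P_{\rm tors}(R),\mathcal F(R))$.*

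1. *If every connective object of $\mathcal C$ receives a surjection from an object of $\mathcal E$, then $\rho$ is an equivalence.*
2. *For the first pair, every connective object in the essential image of $\rho$ receives such a surjection.*

*Proof.* (1) Let $V,W\in\mathcal E$ and $\xi:V\to W[i]$ with $i\ge1$. The fibre of $\xi$ is connective and surjects onto $V$. A surjection from an object of $\mathcal E$ onto this fibre therefore effaces $\xi$. Lemma 2.2 and dévissage give full faithfulness.

If $M\notin\mathcal E$ has amplitude in $[-m,0]$, the fibre of a surjection from an object of $\mathcal E$ onto $M$ has amplitude in $[-m+1,0]$. Essential surjectivity follows by induction and shifting.

(2) Represent the object by a bounded complex $V^\bullet$. If its top degree is $m>0$, connectivity implies that $V^{m-1}\to V^m$ is surjective, so we can replace these two terms by the kernel. Eventually the complex lies in degrees $\le0$, and $V^0$ gives the surjection. ∎

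## 3. Killing degree two cohomology modulo $p$

In this section $A$ is any $\mathbb F_p$-algebra and $Y=A_1^{\rm syn}$. Differentials and the cotangent complex $L_A$ are taken over $\mathbb F_p$. The Hodge point $\operatorname{Spec}A\times B\mathbb G_m\to A^{\rm syn}$ factors through $Y$. In this section $\mathrm{gr}^\bullet N$ denotes pullback along this factorization, so it consists of perfect complexes over $A$.

### 3.1. The two filtrations

The stack $A^{\mathcal N}\otimes\mathbb F_p$ lies over $[\operatorname{Spec}\Lambda/\mathbb G_m]$, where
$$\Lambda=\mathbb F_p[u,t]/(ut),\qquad \deg u=1,\quad\deg t=-1.$$
The two open substacks glued to form $Y$ are $t\ne0$ and $u\ne0$. The twist $\mathcal O\{1\}$ is the shift of grading, with its trivializations $t^{-1}$ and $u$ identified.

For a perfect complex $N$ on $Y$, let
$$\mathrm{Fil}^iN,\qquad\mathrm{Conj}_iN,\qquad\mathrm{Hdg}^iN$$
be the cohomology complexes of $N\{i\}$ on the derived base changes of $A^{\mathcal N}\otimes\mathbb F_p$ from $\Lambda$ to $\mathbb F_p[t]$, $\mathbb F_p[u]$ and $\mathbb F_p$, respectively. Let $\mathrm{dR}\,N$ be the cohomology of $N$ on the common open substack. There are maps $\mathrm{Fil}^iN\to\mathrm{dR}\,N\leftarrow\mathrm{Conj}_iN$ and cofibre sequences
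$$\mathrm{Fil}^{i+1}N\xrightarrow{t}\mathrm{Fil}^iN\to\mathrm{Hdg}^iN,\qquad \mathrm{Conj}_{i-1}N\xrightarrow{u}\mathrm{Conj}_iN\to\mathrm{Hdg}^iN.$$
All of these are exact in $N$ and compatible with cup products. Since $\Lambda=\mathbb F_p[t]\times_{\mathbb F_p}\mathbb F_p[u]$, the gluing gives a fibre sequence
$$R\Gamma(Y,N\{1\})\to\mathrm{Fil}^1N\oplus\mathrm{Conj}_1N\to\mathrm{dR}\,N\oplus\mathrm{Hdg}^1N.\tag{3}$$
Each component of the last map is the difference of the two natural maps.

Call $N$ *effective* if it is perfect and connective and $\mathrm{gr}^iN=0$ for $i<0$. Effective complexes are closed under tensor products and extensions.

**Lemma 3.1.** *If $N$ is effective, then*
$$\mathrm{Fil}^0N\simeq\mathrm{dR}\,N,\qquad\mathrm{Conj}_0N\simeq\mathrm{Hdg}^0N\simeq\mathrm{gr}^0N.$$
*Moreover $\mathrm{Hdg}^1\mathcal O\simeq L_A[-1]$, and cup product gives a cofibre sequence*
$$L_A[-1]\otimes_A\mathrm{gr}^0N\to\mathrm{Hdg}^1N\to\mathrm{gr}^1N.$$
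*The boundary map $H^0\mathrm{Hdg}^0\mathcal O\to H^1\mathrm{Hdg}^1\mathcal O$ of the filtration $\mathrm{Fil}^\bullet$ is $d:A\to\Omega_A^1$, up to sign.*

*Proof.* Adjoining all $p$-power roots of a set of generators gives a quasisyntomic cover of $A$ with semiperfect Čech nerve. The complexes above satisfy descent along it, and so does the cotangent complex [BMS, Theorem 3.1]. As the $\mathrm{gr}^iN$ are perfect, it suffices to make the identifications naturally for semiperfect $A$.

In that case the three base changes are quotients by $\mathbb G_m$ of spectra of graded animated rings. These rings are the Rees algebras of the Hodge and conjugate filtrations on derived de Rham cohomology, and their common associated graded
$$B=\bigoplus_{j\ge0}(\wedge^jL_A)[-j].$$
This follows from (I) and the description of the Nygaard filtration in [BMS, §8]; see also [Bh, Chapters 2–3]. The assertions about $\mathcal O$ follow.

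The graded $B$-module $\bigoplus_i\mathrm{Hdg}^iN$ is perfect, and its base change to $B_0=A$ is $\mathrm{gr}^\bullet N$. Tensoring with the ideals $B_{\ge j}$ gives a finite filtration of $\mathrm{Hdg}^iN$ with graded pieces
$$(\wedge^jL_A)[-j]\otimes_A\mathrm{gr}^{i-j}N.$$
This describes $\mathrm{Hdg}^0N$ and $\mathrm{Hdg}^1N$, and shows that $\mathrm{Hdg}^iN=0$ for $i<0$.

Consequently the maps $\mathrm{Fil}^0N\to\mathrm{Fil}^{-1}N\to\cdots$ are isomorphisms, and their colimit is $\mathrm{dR}\,N$. Finally, $\bigoplus_i\mathrm{Conj}_iN$ is perfect over a nonnegatively graded ring. So $\mathrm{Conj}_iN$ vanishes for $i\ll0$, and hence for all $i<0$. ∎

For effective $N$, define the $A$-modules
$$g(N)=H^0\mathrm{gr}^0N,\qquad c(N)=H^1\mathrm{Hdg}^1N.$$
By Lemma 3.1, the complexes $\mathrm{Hdg}^1N$ and $\mathrm{Conj}_1N$ lie in degrees $\le1$, and cup product is a surjection
$$\Omega_A^1\otimes_Ag(N)\twoheadrightarrow c(N).\tag{4}$$
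Also $H^i\mathrm{Fil}^1N\simeq H^i\mathrm{dR}\,N$ for $i\ge2$, and there is an exact sequence
$$g(N)\xrightarrow{\delta}H^1\mathrm{Fil}^1N\to H^1\mathrm{dR}\,N\to0.\tag{5}$$

Put
$$Z(N)=H^1\mathrm{Fil}^1N\times_{H^1\mathrm{dR}\,N}H^1\mathrm{Conj}_1N.$$
Let $a,b:Z(N)\to c(N)$ be the additive maps induced by the first and second factors. Let $h:H^1(Y,N\{1\})\to c(N)$ be the restriction map. The long exact sequence of (3), together with the facts just listed, gives
$$H^i(Y,N\{1\})=0\quad(i\ge3),\qquad H^2(Y,N\{1\})\simeq\operatorname{coker}(a-b),\tag{6}$$
and
$$\operatorname{im}h=\{a(z):z\in Z(N),\ a(z)=b(z)\}.\tag{7}$$

### 3.2. Good complexes

Call an effective complex $N$ *good* if $b(\ker a)=c(N)$.

Let $Q$ be the pullback to $Y$ of the following bundle on $(\mathbb F_p)_1^{\rm syn}$. Take the free graded $\Lambda$-module with basis $x,y$ of degrees $0,1$. Glue its fibres at $u=1$ and $t=1$ by exchanging $x$ and $y$. This is a supersingular $F$-gauge modulo $p$. It is effective, and the dual basis shows that $Q^\vee\{-1\}\simeq Q$.

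**Lemma 3.2.** *Let $N$ and $N'$ be effective.*

1. *If $N$ is good, then $H^i(Y,N\{1\})=0$ for $i\ge2$, and $\operatorname{im}h$ generates the $A$-module $c(N)$.*
2. *If $N$ is good, so is $N\otimes N'$.*
3. *If $N$ is good and $N'\to N$ is a surjection for which $c(N')\to c(N)$ is injective, then $N'$ is good.*
4. *The bundle $Q$ is good.*

*Proof.* (1) The map $a-b$ is surjective, so the vanishing follows from (6).

For $m\in g(N)$, the pair $(\delta m,0)$ lies in $Z(N)$. Put $\partial m=a(\delta m,0)$. Choose $z$ with $a(z)=0$ and $b(z)=\partial m$. Both $a$ and $b$ send $z+(\delta m,0)$ to $\partial m$, so $\partial m\in\operatorname{im}h$ by (7).

The map $\partial$ is the first differential of the filtered module $\mathrm{Fil}^\bullet N$ over the filtered algebra $\mathrm{Fil}^\bullet\mathcal O$. It therefore satisfies the Leibniz rule
$$\partial(rm)-r\,\partial m=\pm\,dr\cdot m\qquad(r\in A).$$
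So the $A$-span of $\operatorname{im}h$ contains every $dr\cdot m$. By (4), it is $c(N)$.

(2) We have $g(N\otimes N')=g(N)\otimes_Ag(N')$. By (4), the group $c(N\otimes N')$ is additively generated by products $wm$ with $w\in c(N)$ and $m\in g(N')$.

Choose $(\alpha,\beta)\in Z(N)$ with $a(\alpha,\beta)=0$ and $b(\alpha,\beta)=w$. Regard $m$ as an element of $H^0\mathrm{Conj}_0N'$, and let $m_{\rm dR}$ be its image in $H^0\mathrm{dR}\,N'=H^0\mathrm{Fil}^0N'$. The pair $(\alpha m_{\rm dR},\beta m)$ lies in $Z(N\otimes N')$. It is killed by $a$ and is sent to $wm$ by $b$.

(3) We first show that $Z(N')\to Z(N)$ is surjective. Let $(\alpha,\beta)\in Z(N)$. The fibre $N''$ of $N'\to N$ is effective, so $H^2\mathrm{Conj}_1N''=0$ and $\beta$ lifts to some $\beta'$. By (5), it can be completed to a pair $(\alpha',\beta')\in Z(N')$. The image of $\alpha'$ is $\alpha+\delta m$ for some $m\in g(N)$. Lift $m$ to $m'\in g(N')$. Then $(\alpha'-\delta m',\beta')$ lifts $(\alpha,\beta)$.

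Now let $w'\in c(N')$ have image $w\in c(N)$. Choose $z\in Z(N)$ with $a(z)=0$ and $b(z)=w$, and lift it to $z'\in Z(N')$. The injectivity hypothesis gives $a(z')=0$ and $b(z')=w'$.

(4) The classes $x\in H^0\mathrm{Conj}_0Q$ and $y\in H^0\mathrm{Fil}^1Q$ have the same image in $H^0\mathrm{dR}\,Q$, by the choice of gluing. By (4), every element of $c(Q)$ has the form $x\omega$ with $\omega\in\Omega^1_A=c(\mathcal O)$.

Since $\mathrm{Conj}_0\mathcal O=A$, we can lift $\omega$ to $\beta\in H^1\mathrm{Conj}_1\mathcal O$. Let $\beta_{\rm dR}$ be its image in $H^1\mathrm{dR}\,\mathcal O=H^1\mathrm{Fil}^0\mathcal O$. Then $z=(y\beta_{\rm dR},x\beta)$ lies in $Z(Q)$, and $b(z)=x\omega$. We have $a(z)=0$, because the image of $\beta_{\rm dR}$ lies in $H^1\mathrm{Hdg}^0\mathcal O=0$. ∎

**Proposition 3.3.** *Suppose that $\Omega_A^1$ is finitely generated. For every $V\in\mathcal V_1(A)$ there is a surjection $V'\to V$ in $\mathcal V_1(A)$ such that*
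$$\operatorname{Ext}^i_Y(V',K)=0$$
*for all $i\ge2$ and all connective $K\in\mathcal P_1(A)$.*

*Proof.* The bundle $E=V^\vee$ is effective, so $Q\otimes E$ is good by Lemma 3.2(2) and (4). The module $c(Q\otimes E)$ is finitely generated by (4). By Lemma 3.2(1), there are classes
$$\xi_1,\dots,\xi_r\in H^1(Y,Q\otimes E\{1\})=\operatorname{Ext}^1_Y(Q^\vee\{-1\},E)$$
such that the $h(\xi_j)$ generate this module. They define an extension of vector bundles
$$0\to E\to E'\to(Q^\vee\{-1\})^{\oplus r}\to0.$$
Applying $\mathrm{Hdg}^1$ gives an exact sequence of $A$-modules
$$H^0\mathrm{Hdg}^0(Q^\vee)^{\oplus r}\to c(E)\to c(E')\to c(Q^\vee\{-1\})^{\oplus r}.$$

On the stack computing $\mathrm{Hdg}^\bullet$, the dual basis vector $x^\vee$ is a split surjection $Q\to\mathcal O$. It induces an $A$-linear surjection $c(Q\otimes E)\to c(E)$. Up to sign, the first map of the exact sequence sends the $j$-th copy of $x^\vee$ to the image of $h(\xi_j)$ under this surjection. Thus the first map is surjective and the last is injective. Since $(Q^\vee\{-1\})^{\oplus r}\simeq Q^{\oplus r}$ is good, $E'$ is good by Lemma 3.2(3).

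Put $V'=(E')^\vee$. It lies in $\mathcal V_1(A)$ and surjects onto $V$. For $K$ as in the statement, $K\{-1\}$ is effective, so $N=E'\otimes K\{-1\}$ is good. Hence $\operatorname{Ext}^i_Y(V',K)=H^i(Y,N\{1\})=0$ for $i\ge2$. ∎

## 4. Lifting surjections

For $M\in\mathcal P(R)$, write $M_n$ for its pullback to $R_n^{\rm syn}$.

**Proposition 4.1.** *Let $A$ be an $\mathbb F_p$-algebra with $\Omega^1_A$ finitely generated, and let $M\in\mathcal P(A)$ be connective. Suppose that $M_1$ receives a surjection from an object of $\mathcal V_1(A)$. Then $M$ receives a surjection from some $V\in\mathcal V(A)$ with $\operatorname{Ext}^i(V,K)=0$ for all $i\ge2$ and all connective $K\in\mathcal P(A)$.*

*Proof.* Choose a surjection $f_1:V_1\to M_1$ whose source has the vanishing property of Proposition 3.3. Applying that property to $V_1$ and to the fibre of $f_1$, we get
$$\operatorname{Ext}^2_Y(V_1,V_1)=0,\qquad \operatorname{Ext}^1_Y(V_1,V_1)\twoheadrightarrow\operatorname{Ext}^1_Y(V_1,M_1).\tag{8}$$

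Suppose that $f_1$ has been lifted to $f_n:V_n\to M_n$. The inclusion $A_n^{\rm syn}\to A_{n+1}^{\rm syn}$ is a square-zero extension by $\mathcal O_Y$. The obstruction to lifting $V_n$ lies in $\operatorname{Ext}^2_Y(V_1,V_1)$, so a lift $V_{n+1}$ exists.

The obstruction to extending $f_n$ to $V_{n+1}$ lies in $\operatorname{Ext}^1_Y(V_1,M_1)$. Changing the lift by $\varepsilon\in\operatorname{Ext}^1_Y(V_1,V_1)$ changes this obstruction by $\pm f_1\circ\varepsilon$. By (8), we can make it zero.

In the limit we obtain $f:V\to M$. By (I), $V$ lies in $\mathcal V(A)$ and $f$ is surjective. Finally, $R\operatorname{Hom}(V,K)$ is derived $p$-complete, and its reduction $R\operatorname{Hom}_Y(V_1,K_1)$ lies in degrees $\le1$. So $R\operatorname{Hom}(V,K)$ also lies in degrees $\le1$. ∎

**Corollary 4.2.** *For such $A$, the functor $D^b(\mathcal V(A))\to\mathcal P(A)$ is fully faithful.*

*Proof.* Between objects of $\mathcal V(A)$, a class of degree one is effaced by the extension it defines. Classes of higher degree are effaced by Proposition 4.1, applied with $M$ equal to their source. Apply Lemma 2.2. ∎

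We next vary the base ring. Let $M\in\mathcal P(R)$ be connective and put $X_0=\operatorname{Spf}R$. For $n\ge1$ and a $p$-nilpotent animated $R$-algebra $C$, let $X_n(C)$ be the space of pairs consisting of $V\in\mathcal V_n(C)$ and a surjection $f:V\to M|_{C_n^{\rm syn}}$.

**Proposition 4.3.** *Each $X_n$ is a derived formal Artin stack, locally of finite presentation over $R$. Each map $X_{n+1}\to X_n$, for $n\geq 0$, is smooth.*

*Proof.* The stack of $V$'s is open in $\mathcal P_n^\simeq$. Over it, $X_n$ is open in $\Gamma_{\rm syn}(V^\vee\otimes M_n)$. Since $V^\vee\otimes M_n$ has weights $\le1$, the first assertion follows from (II).

Let $(V,f)\in X_{n+1}(C)$ and put $K=\operatorname{fib}f$. Subtracting the identity identifies the space of endomorphisms of $V$ over $M_{n+1}$ with $\operatorname{Map}(V,K)$. Let $V_1$ and $K_1$ be the restrictions to $C_1^{\rm syn}$. It follows that the relative loop space of $X_{n+1}\to X_n$ at $(V,f)$ is $\Gamma_{\rm syn}(V_1^\vee\otimes K_1)$ if $n\ge1$. If $n=0$, it is the open neighbourhood of zero in this stack on which the endomorphism is invertible.

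Passing to the loop space shifts the tangent complex by $[-1]$. By (II), the relative tangent complex at $(V,f)$ is therefore
$$\mathrm{gr}^{-1}(V_1^\vee\otimes K_1).$$
This is perfect and connective, because $K$ is connective. Hence the map is smooth. ∎

**Corollary 4.4.** *If $M|_{R/p}$ receives a surjection from an object of $\mathcal V(R/p)$, then $M$ receives one from an object of $\mathcal V(R)$.*

*Proof.* We are given compatible points $\bar x_n\in X_n(R/p)$. Suppose that $x_n\in X_n(\operatorname{Spf}R)$ lifts $\bar x_n$. The fibre of $X_{n+1}\to X_n$ over $x_n$ is smooth over $\operatorname{Spf}R$. Its point $\bar x_{n+1}$ therefore lifts successively to every $R/p^m$. This gives $x_{n+1}$ over $x_n$, and the system $(x_n)$ is the required surjection. ∎

**Lemma 4.5.** *If $A$ is a perfect $\mathbb F_p$-algebra, every connective $N\in\mathcal P_1(A)$ receives a surjection from an object of $\mathcal V_1(A)$.*

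*Proof.* Here $A^{\mathcal N}\otimes\mathbb F_p=[\operatorname{Spec}(A[u,t]/(ut))/\mathbb G_m]$. Lift finitely many homogeneous generators of $H^0\mathrm{gr}^\bullet N$. This gives a surjection $f$ onto the pullback of $N$ from a free graded module $P$ with generators in degrees $-1$ and $0$.

Restrict $f$ along the two open embeddings of $\operatorname{Spec}A$ and use the gluing of $N$. We obtain two surjections $\alpha,\beta$ from $A^r$ onto the same connective complex. Each factors through the other, up to homotopy. Thus the maps
$$(\alpha,0),\quad(\alpha,\beta),\quad(0,\beta),\quad(\beta,0)$$
on $A^r\oplus A^r$ differ successively by automorphisms. Glue $P\oplus P$ by the composite automorphism. After a choice of homotopy, $(f,0)$ descends to the required surjection. ∎

## 5. Descent along Frobenius

For an $\mathbb F_p$-algebra $A$ with $\Omega^1_A$ finitely generated, let $\mathcal T(A)\subset\mathcal P(A)$ be the essential image of $D^b(\mathcal V(A))$. By Corollary 4.2 it is a stable subcategory, equivalent to $D^b(\mathcal V(A))$. We prove that $\mathcal T(A)=\mathcal P(A)$.

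Write $\mathrm{Fr}$ for the absolute Frobenius and $M^{(m)}=(\mathrm{Fr}^m)^*M$.

**Lemma 5.1.** *Suppose that $\Omega_A^1$ is finitely generated, and let $M\in\mathcal P(A)$.*

1. *For some $m\ge0$, we have $M^{(m)}\in\mathcal T(A)$.*
2. *For some faithfully flat étale map $A\to A'$, we have $M|_{A'}\in\mathcal T(A')$.*

*Proof.* Finite generation of $\Omega^1$ passes to étale algebras. After shifting, assume that $M$ has amplitude in $[-s,0]$. We use induction on $s$, the case $s=0$ being trivial.

By Lemma 4.5, the stack $X_1$ attached to $M$ has a point over $A_{\rm perf}=\operatorname{colim}_{\rm Fr}A$. Since $X_1$ is locally of finite presentation, it acquires a section after pullback by a power of Frobenius. The same point shows that $X_1\to\operatorname{Spec}A$ is surjective. It is also smooth, so it acquires a section over a faithfully flat étale algebra.

After either base change, Proposition 4.1 gives a surjection $V\to M$ from a vector bundle with weights in $\{0,1\}$. Its fibre has amplitude in $[-s+1,0]$, and the induction hypothesis applies to it. ∎

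For any $\mathbb F_p$-algebra $A$, let $\mathcal L(A)$ be the stable $\infty$-category of pairs $(L,f)$, with $L$ a perfect $A$-complex and $f:\mathrm{Fr}^*L\to L$. These categories satisfy étale descent. Let $\mathcal L^0(A)$ be the subcategory where $L$ is a finite projective module. Then
$$D^b(\mathcal L^0(A))\simeq\mathcal L(A).\tag{9}$$
Indeed, if $L$ is connective, choose a surjection $P\to L$ with $P$ finite free. Since $\mathrm{Fr}^*P$ is projective, $f$ lifts to a map $\mathrm{Fr}^*P\to P$. The proof of Lemma 2.3(1) now applies verbatim.

The objects of $\mathcal L^0(A)$ are the finite projective commutative $p$-Lie algebras. They correspond to finite locally free commutative group schemes $H(L,f)$ killed by Frobenius [SGA3, VII$_{\rm A}$, §7]. The functor $H$ is exact and commutes with base change. For a $p$-divisible group $G$, the kernel of the relative Frobenius is $H(\operatorname{Lie}G)$. By (9), the functor $\mathbb M\circ H$ extends to an exact functor, natural in $A$,
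$$\mathcal H:\mathcal L(A)\to\mathcal P(A).$$

**Lemma 5.2.** *Every $H(L,f)$ embeds in a $p$-divisible group over $A$. If $\Omega_A^1$ is finitely generated, then $\mathcal H$ takes values in $\mathcal T(A)$.*

*Proof.* Adding a summand with zero $p$-operation, we may assume that $L=A^r$. Let $[f]$ be the matrix over $W(A)$ of Teichmüller lifts of the entries of $f$. Consider the following matrices, with blocks of size $r$:
$$\Psi=\begin{pmatrix}[f]&0&0&1\\0&0&1&0\\1&0&0&0\\0&1&0&0\end{pmatrix},\qquad
\Psi^{-1}=\begin{pmatrix}0&0&1&0\\0&0&0&1\\0&1&0&0\\1&0&-[f]&0\end{pmatrix}.$$
Take $\Psi$ as the structure matrix of a display of height $4r$ and dimension $2r$, in the sense of Zink [Zi, §1].

Zink's nilpotence condition asks that the lower right $2r\times2r$ block of $\Psi^{-1}$, reduced to $A$, be nilpotent under Frobenius-twisted iteration. It holds because that block is strictly triangular. The display therefore defines a formal $p$-divisible group $G$ over $A$ [Zi, §3].

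By Zink's presentation of the Cartier module of $G$ (loc. cit.), the operator $F$ acts on $\operatorname{Lie}G=A^{2r}$ by the reduction of the upper left $2r\times2r$ block of $\Psi$. This operator is the $p$-operation. Hence
$$\operatorname{Lie}G=(A^r,f)\oplus(A^r,0),$$
and $H(L,f)$ is a direct factor of the Frobenius kernel of $G$.

Lemma 2.1, applied to $G\to G/H(L,f)$, shows that $\mathbb M(H(L,f))$ is the cofibre of a map in $\mathcal V(A)$. The last assertion follows from (9) and the stability of $\mathcal T(A)$. ∎

**Proposition 5.3.** *If $\Omega_A^1$ is finitely generated, then $\mathcal T(A)=\mathcal P(A)$.*

*Proof.* We claim that every $M\in\mathcal P(A)$ fits into a cofibre sequence
$$M\to M^{(1)}\to\mathcal H(\ell),\qquad\ell\in\mathcal L(A).\tag{10}$$

For a $p$-divisible group $G$ over any $\mathbb F_p$-algebra $B$, Lemma 2.1 applied to the relative Frobenius gives a cofibre sequence
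$$\mathbb M(G)\to\mathbb M(G)^{(1)}\to\mathcal H(\operatorname{Lie}G).$$
Each term is exact in $G$, and the sequence is natural in $G$ and $B$. No higher coherence needs checking: the first arrow lies in the ordinary category $\mathcal V(B)$, and its cofibre is identified in the ordinary category $\mathcal F(B)$.

By the universal property of $D^b$, the functor $\operatorname{Lie}$ extends to $D^b(\mathcal V(B))\to\mathcal L(B)$, and we obtain cofibre sequences
$$\rho W\to(\rho W)^{(1)}\to\mathcal H(\operatorname{Lie}W),\tag{11}$$
natural in $W\in D^b(\mathcal V(B))$ and in $B$.

Choose $A\to A'$ for $M$ as in Lemma 5.1(2), and let $A^\bullet$ be its Čech nerve. Every $A^j$ has finitely generated differentials, and $M|_{A^j}\in\mathcal T(A^j)$. By Corollary 4.2, the descent datum of $M$ is an object
$$W\in\operatorname{Tot}D^b(\mathcal V(A^\bullet)).$$
Put $\ell=\operatorname{Lie}W\in\operatorname{Tot}\mathcal L(A^\bullet)=\mathcal L(A)$. Since $\operatorname{Tot}\mathcal P(A^\bullet)=\mathcal P(A)$, the sequences (11) descend to (10).

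By (10) and Lemma 5.2, $M^{(1)}\in\mathcal T(A)$ implies $M\in\mathcal T(A)$, for every $M$. Lemma 5.1(1) and descending induction finish the proof. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By Corollary 4.4, we may assume that $R=A$ is an $\mathbb F_p$-algebra. If $\Omega^1_A$ is finitely generated, apply Proposition 5.3 and Lemma 2.3(2).

Now let $A$ be arbitrary and suppose that $p^k$ kills $M$. By (II), the restriction $M_k$ descends to some $N\in\mathcal P_k(A_0)$, where $A_0\subset A$ is a finitely generated subring. Connectivity is detected on the perfect complex $\mathrm{gr}^\bullet N$, so after enlarging $A_0$ we may assume that $N$ is connective.

By the first case, $i_*N\in\mathcal P(A_0)$ receives a surjection from an object of $\mathcal V(A_0)$. Base change gives a surjection
$$V\to i_*M_k=M/p^k\simeq M\oplus M[1].$$
Compose it with the projection to $M$. ∎

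**Proof of Theorem B(1) and (2).** We check the hypothesis of Lemma 2.3(1). For part 2 it is Theorem A.

If $M\in\mathcal P_{\rm tors}(R)$ is connective, the surjection $V\to M$ of Theorem A factors through some $V/p^k\in\mathcal F(R)$. If $N\in\mathcal P_n(R)$ is connective, Theorem A gives a surjection $V\to i_*N$, and its adjoint $V_n\to N$ is a surjection. ∎

**Proof of Theorem B(3).** Mapping spectra in $\mathcal P(R)$ are $p$-complete, so it suffices to show that $\rho$ is an isomorphism on mapping spectra modulo $p$. By dévissage, it suffices to apply Lemma 2.2 to $W=[U\xrightarrow pU]$, in degrees $-1$ and $0$, for $U\in\mathcal V(R)$. Bijectivity in degrees $\le0$ follows from the five lemma.

Let $\xi:V\to(U/p)[i]$ with $V\in\mathcal V(R)$ and $i\ge1$. It factors through some $\bar\xi:V/p\to(U/p)[i]$. The fibre of $\bar\xi$ is connective and torsion, and it surjects onto $V/p$. Theorem A therefore gives a surjection $V'\to V/p$ that kills $\bar\xi$, with $V'\in\mathcal V(R)$.

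The fibre product $V''=V\times_{V/p}V'$ is an extension of $V'$ by $V$, so it lies in $\mathcal V(R)$. The projection $V''\to V$ is a surjection that kills $\xi$. ∎

**Proof of Corollary C.** The group scheme is defined over a finitely generated subring, and the $p$-completion of that subring maps to the given ring. So we may assume that the base $R$ is Noetherian.

For $H\in\mathrm{FFG}(R)$, Theorem A gives a surjection $V\to\mathbb M(H)$ with $V\in\mathcal V(R)$. Its fibre $V'$ lies in $\mathcal V(R)$, since $\mathbb M(H)$ has amplitude in $[-1,0]$. By Lemma 2.1, the map $V'\to V$ corresponds to an isogeny with kernel $H$. ∎

**Proof of Corollary D.** Let $N$ be a connective perfect complex on $R_1^{\rm syn}$ with weights $\le1$, and let $i\ge3$. By (II), the tangent complex of $\Gamma=\Gamma_{\rm syn}(N[i])$ lies in degrees $\le-2$. So the maps $\Gamma(R/p^{m+1})\to\Gamma(R/p^m)$ have nonempty simply connected fibres. Hence
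$$H^i(R_1^{\rm syn},N)=\pi_0\Gamma(R)=\pi_0\Gamma(R/p)=0,$$
where the last equality is (6) applied to $N\{-1\}$. By dévissage and $p$-completeness, the same vanishing holds on $R_n^{\rm syn}$ and on $R^{\rm syn}$.

By Theorem B, the Yoneda groups in question are the cohomology groups of $\mathbb M(G)^\vee\otimes\mathbb M(G')$. This complex has weights $\le1$. It is a vector bundle in the cases of $\mathrm{BT}$ and $\mathrm{BT}_n$, and has amplitude in $[-1,1]$ in the case of $\mathrm{FFG}$. This proves the vanishing.

For optimality, let $K$ be a field of characteristic $p$. Theorem B(1), (III) and the sequence $\mathcal O\xrightarrow p\mathcal O\to\mathcal O/p$ give
$$\operatorname{Ext}^3_{\mathrm{FFG}(K)}(\mathbb Z/p,\mu_p)\simeq H^2_{\rm fppf}(K,\mu_p)=\operatorname{Br}(K)[p].$$
This is nonzero for $K=\mathbb F_p((t))$. ∎

## 7. The finiteness hypothesis cannot be dropped

**Proof of Theorem B(4).** Write $K=k(y_0,y_1,\dots)$ with $k=\mathbb F_p(x)$. By Artin–Schreier theory, $H^1(k,\mathbb Z/p)$ is infinite-dimensional and $H^2(k,\mathbb Z/p)=0$. We can therefore choose continuous characters $\chi_0,\chi_1,\dots:\operatorname{Gal}_k\to\mathbb Z_p$ that are linearly independent modulo $p$. Define sums of classes of cyclic algebras by
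$$\xi_n=\sum_{j=0}^{n-1}(\chi_j\bmod p^{n-j},\,y_j)\in\operatorname{Br}(K)[p^n].$$
Then $p\xi_{n+1}=\xi_n$. By (III) and the Milnor exact sequence, the $\xi_n$ are the reductions of a class
$$\xi\in H^2(K^{\rm syn},\mathcal O\{1\})=\operatorname{Ext}^2(\mathcal O,\mathcal O\{1\}).$$

We first compute the index of $\xi_n$. The characters $\chi_j\bmod p^{n-j}$, for $j<n$, cut out an extension $k'/k$ with group $\prod_{j<n}\mathbb Z/p^{n-j}$. Let $\sigma_j$ be its standard generators. Form the skew polynomial ring over $k'[y_n,y_{n+1},\dots]$ in commuting variables $z_0,\dots,z_{n-1}$, where $z_j$ acts through $\sigma_j$. This ring is a domain. Setting $y_j=z_j^{p^{n-j}}$ for $j<n$ identifies its central localization with the tensor product of our cyclic algebras. That tensor product is therefore a division algebra, and
$$\operatorname{ind}(\xi_n)=p^{n(n+1)/2}.\tag{12}$$

Suppose that $\xi$ is killed by a surjection $V\to\mathcal O$ in $\mathcal V(K)$. This corresponds to a surjection $G\to\mathbb Q_p/\mathbb Z_p$ whose kernel is $p$-divisible, of some height $h$. The fibre of $G[p^n]\to\mathbb Z/p^n$ over $1$ is a finite scheme of degree $p^{nh}$. It has a point over a field $K'$ with $[K':K]\le p^{nh}$.

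Such a point is a section of $V/p^n$ over $(K')^{\rm syn}$ lifting the section $1$ of $\mathcal O/p^n$. Hence $K'$ splits $\xi_n$. By (12), we get $n(n+1)/2\le nh$ for all $n$, which is impossible.

So $\xi$ is not effaceable. Yoneda classes are effaceable, so the functor is not full. The fibre of $\xi:\mathcal O\to\mathcal O\{1\}[2]$ is a connective object of $\mathcal P(K)$, and any surjection onto it from an object of $\mathcal V(K)$ would efface $\xi$. By Lemma 2.3(2), this fibre is not in the essential image. ∎
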